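\documentclass{amsart}
\usepackage{amssymb, amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rd}{rd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\oq}{\oQ^{\times}}
\newcommand{\di}{\mathrm{div}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\dla}{\,\mathrm{d}\lambda}
\numberwithin{equation}{section}

\begin{document}

\title[Lehmer's inequality]{Lehmer's inequality\\ with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 11R06, 11R29, 11S15}
\keywords{Weil height, Mahler measure, Lehmer's problem, wild ramification}

\begin{abstract}
Let $\alpha\neq0$ be an algebraic number which is not a root of unity, and let $P$ be the product of the
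primes that ramify in $\Q(\alpha)$. We prove that Dobrowolski's lower bound for the Mahler measure of
$\alpha$ holds with the degree replaced by $P$. In particular, Lehmer's conjecture is true in the maximal
extension of $\Q$ unramified outside any finite set $S$ of primes. More generally, let $K$ have bounded
root discriminant, and let $K(\alpha)/K$ be unramified outside $S$. If no positive power of $\alpha$ lies
in $K$, then the distance in the Weil height from $\alpha$ to the roots of elements of $K^{\times}$ is at
least $c(K,S)/[K(\alpha):K]$. The proofs combine the recent spectral height inequality of OpenAI, which we
quote, with a new inequality that bounds wild ramification in terms of the height.
\end{abstract}

\maketitle

\section{Introduction}

We fix an algebraic closure $\oQ$ of $\Q$, and let $h:\oq\to[0,\infty)$ denote the absolute logarithmic
Weil height. The Mahler measure $M(\alpha)$ is given by
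\[
\log M(\alpha)=[\Q(\alpha):\Q]\,h(\alpha).
\]
For a subgroup $\Gamma\subseteq\oq$, let $\Gamma^{\di}$ be the group of numbers having a positive power in
$\Gamma$, and put
\[
h_{\Gamma}(\alpha)=\inf\{h(\alpha/\gamma):\gamma\in\Gamma\}.
\]
If $K\subseteq\oQ$ is a field we abbreviate $(K^{\times})^{\di}$ to $K^{\di}$. Grizzard and Vaaler
\cite{GV} studied the two functions
\[
V_K(\alpha)=h_{K^{\di}}(\alpha),\qquad
W_K(\alpha)=\max\big\{h(\sigma\alpha/\alpha):\sigma\in\Aut(\oQ/K)\big\},
\]
and showed in \cite[Theorem 1.1]{GV} that
\begin{equation}\label{gv}
\tfrac12W_K(\alpha)\le V_K(\alpha)\le W_K(\alpha).
\end{equation}
It follows that a number outside $K^{\di}$ has positive distance from $K^{\di}$.

Behind such statements lies the problem of deciding how small $h_{\Gamma}(\alpha)$ can be in terms of the
degree of $\alpha$. The basic case, in which $\Gamma$ is trivial, is Lehmer's problem \cite{lehmer}. The
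conjecture is that $\log M(\alpha)$ exceeds a positive absolute constant unless $\alpha$ is a root of
unity. R\'emond \cite{remond} extended this conjecture to groups of finite rank. Apart from the value of
the constant, the best general estimate is that of Dobrowolski \cite{dob}: if $\alpha$ has degree $d$ and
is not a root of unity, then
\begin{equation}\label{dob}
\log M(\alpha)\ge c_0\Big(\frac{\log\log3d}{\log3d}\Big)^3,
\end{equation}
where $c_0>0$ is absolute. Our first result removes the degree from (\ref{dob}).

\begin{theorem}\label{thm1}
There is an absolute constant $c_1>0$ with the following property. Let $\alpha\in\oq$ not be a root of
unity, and let $P$ be the product of the distinct primes that ramify in $\Q(\alpha)$. Then
\[
\log M(\alpha)\ge c_1\Big(\frac{\log\log3P}{\log3P}\Big)^3.
\]
\end{theorem}

Let $S$ be a finite set of rational primes. For a number field $k$, let $k_S$ be the maximal extension of
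$k$ which is unramified at every finite place not lying over $S$. No condition is imposed over $S$ or at
infinity. For an arbitrary field $K\subseteq\oQ$, let $K_S$ be the union of the fields $k_S$ as $k$ runs
over the number fields in $K$.

\begin{corollary}\label{cor1}
Let $S$ be a set of $s\ge1$ primes. Then Lehmer's conjecture holds in $\Q_S$. More precisely, $\log M$
takes only finitely many values in $[0,1/(30s)]$ on the group $\Q_S^{\times}$.
\end{corollary}

The root discriminant of a number field $k$ is $\rd(k)=|\disc k|^{1/[k:\Q]}$. A field $K\subseteq\oQ$ has
\emph{bounded root discriminant} if $\rd(k)$ is bounded for the number fields $k\subseteq K$. Examples are
number fields, their maximal unramified extensions, and the maximal tamely ramified subextension of
$\Q_S$.

\begin{theorem}\label{thm2}
Let $K$ have bounded root discriminant, let $S$ be a finite set of primes, and let $R\ge1$. There is a
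constant $c=c(K,S,R)>0$ such that every $\alpha\in\oq$ with $[K_S(\alpha):K_S]\le R$ satisfies
\begin{align}
h(\alpha)&\ge\frac{c}{[K(\alpha):K]}\quad\text{if $\alpha$ is not a root of unity,}\label{rel1}\\
V_K(\alpha)&\ge\frac{c}{[K(\alpha):K]}\quad\text{if $\alpha\notin K^{\di}$.}\label{rel2}
\end{align}
\end{theorem}

The dependence on the degree cannot be improved, as one sees from $K=\Q$, $S=\{2\}$, and
$\alpha=(1+\sqrt2)^{1/2^n}$. For a number field $K$ and unrestricted $\alpha$, Grizzard \cite{grizzard}
obtained (\ref{rel2}) with the degree raised to the power $2+\varepsilon$. In the language of
approximation, (\ref{rel2}) reads as follows.

\begin{corollary}\label{cor2}
Let $K$, $\alpha$, and $c$ be as in Theorem \ref{thm2}. If a single integer $m\ge1$ and a single
$\beta\in K^{\times}$ satisfy
\[
h(\alpha^m/\beta)<\frac{c\,m}{[K(\alpha):K]},
\]
then a positive power of $\alpha$ lies in $K^{\times}$.
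\end{corollary}

\begin{proof}
An $m$th root of $\beta$ belongs to $K^{\di}$, so $V_K(\alpha)\le m^{-1}h(\alpha^m/\beta)$. Now use
(\ref{rel2}).
\end{proof}

Taking $K=\Q$ and $R=2$ in (\ref{rel1}), we get a case of Salem's problem in which only the trace field is
restricted.

\begin{corollary}\label{cor3}
For each finite set $S$ of primes, the Salem numbers $\tau$ such that $\Q(\tau+\tau^{-1})$ is unramified
outside $S$ are bounded away from $1$.
\end{corollary}

Lehmer's conjecture is known for nonreciprocal numbers \cite{smyth}, for generators of Galois extensions
\cite{AD}, in abelian extensions \cite{ADv}, and in Galois extensions with bounded local degree at some
prime \cite{BZ}. Matveev \cite{matveev} improved (\ref{dob}) when the discriminant is nearly as large as
$d^d$. For R\'emond's conjecture in radical towers, see \cite{CDPT}.

The work closest to ours is that of Jha and Thangadurai \cite{JT}, and the independent work of Chen
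\cite{chen} described in \cite[Section 1.9]{JT}. From the spectral height inequality of OpenAI \cite{OAI}
these authors deduce the inequality stated below as Theorem \ref{spec}. They conclude that a field of
bounded root discriminant contains no numbers of arbitrarily small positive height, which settles the case
of tame ramification over $S$. They also treat certain wildly ramified fields, such as composita of normal
closures of fields with uniformly small truncated different and, in \cite{JT}, virtually nilpotent towers.
In those fields the bounds of \cite{JT} go well beyond Lehmer's. In our results the Galois group is
arbitrary, and so is the depth of the ramification over $S$.

All the results stated so far depend on Theorem \ref{spec}. That theorem comes from preprints of December
2026, and we use it without reproving it. We also stress that our constants depend on the ramified primes.
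We do not prove Lehmer's conjecture in full, nor R\'emond's conjecture over the field generated by a
divisible group.

The new ingredient is Theorem \ref{wild}, which is independent of Theorem \ref{spec}. It says that deep
wild ramification forces the Mahler measure to be large, unless it comes from extracting a root. Here is a
special case.

\begin{theorem}\label{thm3}
Let $\alpha$ have degree $d\ge3$, and assume that $\Q(\alpha^m)=\Q(\alpha)$ for all $m\ge1$. If $p^{\nu}$
is the exact power of a prime $p$ dividing $\disc\Q(\alpha)$, then
\[
p^{\nu/d}\le3p\,M(\alpha)^2\log d.
\]
\end{theorem}

For comparison, $\alpha=2^{1/d}$ with $d$ a power of $p$ has $M(\alpha)=2$ and $p^{\nu/d}\ge d$. In the
next section we set up the notation and explain why the saving from $d$ to $\log d$ is enough.

\section{The different as a function on the space of places}

It is convenient to use the measure space $(Y,\lambda)$ of Allcock and Vaaler \cite{AV}. Here $Y$ is the
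set of places of $\oQ$, and $\|\ \|_y$ is the absolute value in $y$ extending a standard absolute value on
$\Q$. The places over a place $v$ of a number field $k$ form a set of measure $[k_v:\Q_v]/[k:\Q]$, and
$\lambda$ is invariant under $\Aut(\oQ/\Q)$. We write $Y_p$ and $Y_{\infty}$ for the sets of places over
$p$ and $\infty$, each of measure $1$, and $Y_0$ for the set of finite places. Every integral below is a
finite weighted sum over the places of some number field. For $\alpha$ and $\beta$ in $\oq$ we have
\begin{equation}\label{pf}
\int_Y\log\|\alpha\|_y\dla(y)=0,\qquad
\int_Y\log\max\{\|\alpha\|_y,\|\beta\|_y\}\dla(y)=h(\alpha/\beta).
\end{equation}

Let $l/k$ be an extension of number fields with different $\fD_{l/k}$. For $y\in Y_0$ define
\[
\Delta_{l/k}(y)=-\log\max\{\|x\|_y:x\in\fD_{l/k}\}.
\]
We use the standard properties of the different in \cite[Chapter III]{serre}. The number
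$\Delta_{l/k}(y)$ depends only on the completions $l_y/k_y$. It is nonnegative, and it vanishes when
$l_y/k_y$ is unramified. It is additive in towers. If $p^{\nu}$ exactly divides $\disc l$, then
\begin{equation}\label{disc}
\int_{Y_p}\Delta_{l/\Q}\dla=\frac{\nu\log p}{[l:\Q]},\quad\text{and so}\quad
\int_{Y_0}\Delta_{l/\Q}\dla=\log\rd(l).
\end{equation}
If an integral element $x$ generates $l_y/k_y$ and has minimal polynomial $f$, then
\begin{equation}\label{gen}
\Delta_{l/k}(y)\le-\log\|f'(x)\|_y,
\end{equation}
and equality holds for a suitable $x$. Over a larger base field the minimal polynomial of $x$ is a monic
integral factor of $f$. Hence for a second finite extension $l'/k$ we have
$\Delta_{ll'/l'}\le\Delta_{l/k}$, that is,
\begin{equation}\label{comp}
\Delta_{ll'/k}\le\Delta_{l/k}+\Delta_{l'/k}.
\end{equation}

Write $t^+=\max\{t,0\}$. For a positive integer $n$, the part of the different which is not absorbed by
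$n$ is measured by
\[
E_{l/k}(n)=\int_{Y_0}\big(\Delta_{l/k}(y)+\log\|n\|_y\big)^+\dla(y).
\]
Since $t\mapsto t^+$ is subadditive, additivity in towers gives
\begin{equation}\label{E1}
E_{l/\Q}(n_0n)\le E_{k/\Q}(n_0)+E_{l/k}(n).
\end{equation}
If $l'$ is conjugate to $l$ over $k$, then (\ref{comp}) and the invariance of $\lambda$ give
\begin{equation}\label{E2}
E_{ll'/k}(n^2)\le2E_{l/k}(n).
\end{equation}

We can now state the result that we quote. It is the second inequality of \cite[Theorem 1.2]{JT}, where it
is derived from \cite[Theorem 2.1]{OAI} with the slightly better constant $0.2157\dots$.

\begin{theorem}[OpenAI; Jha and Thangadurai]\label{spec}
Let $l$ be a number field, let $\beta\in l^{\times}$ not be a root of unity, and let $n$ be a positive
integer. Then
\[
2n\,h(\beta)+E_{l/\Q}(n)>\tfrac15.
\]
\end{theorem}

We outline the proof of Corollary \ref{cor1}. Let $l=\Q(\alpha)\subseteq\Q_S$ have degree $d$. Hensel's
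bound for the different provides an integer $n\ll_Sd^{\,s}$ with $E_{l/\Q}(n)=0$. Theorem \ref{spec} then
gives only $h(\alpha)\gg_Sd^{-s}$, which is weaker than (\ref{dob}) as soon as $s\ge2$.

To do better, we arrange in Section 3 that no quotient of two distinct conjugates of $\alpha$ is a root of
unity. Let $q$ be a power of $p\in S$, and suppose that the different at $p$ is not absorbed by $q$. We
show in Section 5 that the conjugates of $\alpha$ are then $p$-adically close to $\zeta\alpha$ for
\emph{every} $q$th root of unity $\zeta$. So the unabsorbed part of the different occurs $q$ times in the
discriminant of $\alpha^q$. The archimedean error term $\log d$ in the estimate for this discriminant
occurs only once, and it is harmless when $q$ is a large multiple of $\log d$. If $M(\alpha)$ is close to
$1$, we obtain an integer $n\ll_S(\log d)^s$ for which $E_{l/\Q}(n)$ is small. As $(\log d)^s\ll_s d$,
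Theorem \ref{spec} now yields Lehmer's inequality.

\section{Reduction to stable numbers}

We call $\beta\in\oq$ \emph{stable} over a field $K\subseteq\oQ$ if $K(\beta^m)=K(\beta)$ for all
$m\ge1$. Equivalently, no quotient of two distinct conjugates of $\beta$ over $K$ is a root of unity. A
number stable over $K$ is stable over every larger field. Reductions of the following kind go back to
Rausch \cite{rausch}, and are used in \cite{chen} and \cite{JT} as well.

\begin{lemma}\label{stable}
Let $\alpha\in\oq$ have degree $d$ over $K$. There is an element $\beta\in K(\alpha)$, stable over $K$ and
of degree $d_0\mid d$ over $K$, such that $\beta/\alpha^{d/d_0}$ is a root of unity. Moreover,
\begin{equation}\label{scale}
d_0\,h_{\Gamma}(\beta)=d\,h_{\Gamma}(\alpha)
\end{equation}
for every subgroup $\Gamma=\Gamma^{\di}$ of $\oq$. In particular $d_0h(\beta)=d\,h(\alpha)$.
\end{lemma}

\begin{proof}
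Choose $m\ge1$ so that the degree $d_0$ of $L=K(\alpha^m)$ over $K$ is least. Then $K(\alpha^{mn})=L$ for
all $n\ge1$. Put $t=d/d_0$ and $\beta=\Norm_{K(\alpha)/L}(\alpha)$. As $\alpha^m\in L$, we have
$\beta^m=\alpha^{mt}$. So $\beta/\alpha^t$ is a root of unity, and for $n\ge1$ we get
\[
L=K(\alpha^{mtn})=K(\beta^{mn})\subseteq K(\beta^n)\subseteq L.
\]
Thus $\beta$ is stable of degree $d_0$. The group $\Gamma$ is divisible and contains all roots of unity,
so $h_{\Gamma}(\beta)=h_{\Gamma}(\alpha^t)=t\,h_{\Gamma}(\alpha)$.
\end{proof}

\section{An inequality from the Vandermonde determinant}

For $\beta\in\oq$ with $\beta\ne1$, and $y\in Y_0$, put
\[
\rho_y(\beta)=\big(-\log\|1-\beta\|_y\big)^+=\log\frac{\max\{1,\|\beta\|_y\}}{\|1-\beta\|_y},\qquad
\rho(\beta)=\int_{Y_0}\rho_y(\beta)\dla(y).
\]
Like the height, $\rho$ takes the same value at conjugate numbers. The next lemma is a homogeneous form of
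the usual comparison between discriminant and height (see \cite{silverman}). The archimedean estimate in
its proof is the one used by Remak \cite{remak}.

\begin{lemma}\label{vdm}
If $\beta_1,\dots,\beta_N$ are distinct elements of $\oq$, then
\[
\sum_{i\ne j}\rho(\beta_j/\beta_i)\le N\log N+\sum_{i\ne j}h(\beta_j/\beta_i),
\]
where the sums are over ordered pairs.
\end{lemma}

\begin{proof}
For $y\in Y$ let
\[
\Phi(y)=\sum_{i\ne j}\log\frac{\|\beta_i-\beta_j\|_y}{\max\{\|\beta_i\|_y,\|\beta_j\|_y\}}.
\]
By (\ref{pf}) the integral of $\Phi$ over $Y$ is $-\sum h(\beta_j/\beta_i)$, and its integral over $Y_0$
is $-\sum\rho(\beta_j/\beta_i)$. It is therefore enough to prove that $\Phi(y)\le N\log N$ for
$y\in Y_{\infty}$.

At such a place we regard the $\beta_i$ as complex numbers $z_i$, ordered so that
$|z_1|\ge\dots\ge|z_N|$. Then $\Phi(y)=2\log|U|$, where
\[
U=\prod_{i<j}(1-z_j/z_i).
\]
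This is a polynomial in the quotients $z_{i+1}/z_i$, each of which lies in the closed unit disk. By the
maximum principle it suffices to bound $|U|$ when all $|z_i|=1$. In that case $|U|=|\det(z_i^{\,j-1})|$,
and Hadamard's inequality gives $|U|\le N^{N/2}$.
\end{proof}

We record an estimate of a type due to Mignotte \cite{mignotte}.

\begin{corollary}\label{mig}
If $\beta\in\oq$ is not a root of unity and $T\ge2$ is an integer, then
\[
\rho(\beta)\le\frac{\log T}{T-1}+\frac{T+1}{3}\,h(\beta).
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{vdm} to $\beta,\beta^2,\dots,\beta^T$. We have $\rho_y(\beta^m)\ge\rho_y(\beta)$ for each
integer $m\ne0$, and $\sum_{i\ne j}|i-j|=T(T^2-1)/3$. Now divide by $T(T-1)$.
\end{proof}

\section{A local estimate for the different}

In this section $F\subseteq L$ are finite extensions of $\Q_p$ inside $\oQ_p$, and $|p|=p^{-1}$. Let
$|\fD|$ be the absolute value of a generator of the different of $L/F$. Let $F_0$ be the maximal
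unramified extension of $F$ in $L$, and let $\Sigma$ be the set of $F_0$-embeddings $L\to\oQ_p$ other than
the inclusion.

\begin{lemma}\label{local}
Let $q=p^a$ with $a\ge1$. Then every $x\in L^{\times}$ satisfies
\[
\prod_{\sigma\in\Sigma}\big|1-(\sigma x/x)^q\big|\le\big(q\,|\fD|\big)^q.
\]
\end{lemma}

\begin{proof}
Let $e=[L:F_0]$, let $\pi$ be a uniformizer of $L$, and let $g(X)=\sum_{i=0}^eg_iX^i$ be the minimal
polynomial of $\pi$ over $F_0$. Then $|\fD|=|g'(\pi)|$. As $L/F_0$ is totally ramified, we have
\begin{equation}\label{orth}
\Big|\sum_{i=0}^{e-1}c_i\pi^i\Big|=\max_i|c_i\pi^i|\qquad\text{for $c_0,\dots,c_{e-1}\in F_0$}.
\end{equation}
For $\sigma\in\Sigma$ put $u_{\sigma}=\sigma\pi/\pi-1$, so that $|u_{\sigma}|\le1$. If we write
$x=\sum c_i\pi^i$ as in (\ref{orth}), then
$\sigma x-x=\sum c_i\pi^i\big((1+u_{\sigma})^i-1\big)$. Hence
\begin{equation}\label{lip}
|\sigma x/x-1|\le|u_{\sigma}|.
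\end{equation}

Next consider the polynomial
\[
G(Z)=\pi^{-e}g\big(\pi(1+Z)\big)=Z\prod_{\sigma\in\Sigma}(Z-u_{\sigma})=\sum_{i=1}^eb_iZ^i.
\]
Its derivative is
\[
G'(Z)=\pi^{1-e}\sum_{i=1}^eig_i\pi^{i-1}(1+Z)^{i-1}.
\]
Applying (\ref{orth}) to $g'(\pi)$, we find that $|ig_i\pi^{i-1}|\le|\fD|$ for each $i$. Also
$|\pi|^{1-e}\le p$, because $|\pi|^e$ is the absolute value of a uniformizer of $F_0$. So every
coefficient of $G'$ has absolute value at most $p|\fD|$, which means that
\begin{equation}\label{coef}
|b_i|\le p\,|\fD|\,|i|^{-1}\qquad\text{for $1\le i\le e$}.
\end{equation}

Let $\theta=p^{-1/(p^{a-1}(p-1))}$. We claim that
\begin{equation}\label{theta}
\theta^{i-1}|i|^{-1}\le p^{a-1}\qquad\text{for all $i\ge1$}.
\end{equation}
Write $|i|^{-1}=p^b$. The claim is clear if $b\le a-1$. If $b\ge a$, then
\[
i-1\ge p^b-p^{a-1}\ge(b-a+1)\,p^{a-1}(p-1).
\]
Thus $\theta^{i-1}\le p^{a-1-b}$, and (\ref{theta}) holds in this case too.

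The Gauss norm of radius $\theta$ is multiplicative. Applying it to $G(Z)/Z$, and using (\ref{coef}) and
(\ref{theta}), we get
\begin{equation}\label{gauss}
\prod_{\sigma\in\Sigma}\max\{\theta,|u_{\sigma}|\}=\max_{1\le i\le e}|b_i|\theta^{i-1}\le q\,|\fD|.
\end{equation}
Every $q$th root of unity $\zeta$ satisfies $|\zeta-1|\le\theta$. So (\ref{lip}) and (\ref{gauss}) give
\[
\prod_{\sigma\in\Sigma}|\zeta-\sigma x/x|\le q\,|\fD|.
\]
The lemma follows on multiplying these $q$ inequalities together.
\end{proof}

\section{Bounds for the different in terms of the height}

\begin{theorem}\label{wild}
Let $k$ be a number field, let $\alpha\in\oq$ be stable over $k$, and let $l=k(\alpha)$ have degree $d$
over $k$. If $p$ is a prime and $q=p^a$ with $a\ge1$, then
\begin{equation}\label{wildeq}
\int_{Y_p}\big(\Delta_{l/k}(y)-\log q\big)^+\dla(y)\le\frac{\log d}{q}+(d-1)W_k(\alpha).
\end{equation}
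\end{theorem}

\begin{proof}
Let $\alpha=\alpha_1,\alpha_2,\dots,\alpha_d$ be the conjugates of $\alpha$ over $k$. Their $q$th powers
are distinct, so Lemma \ref{vdm} applies to them. The group $\Aut(\oQ/k)$ permutes the conjugates
transitively and preserves $\rho$ and $h$. Therefore each value of $i$ contributes the same amount to the
sums in that lemma. Dividing by $d$, we obtain
\begin{equation}\label{upper}
\sum_{j=2}^d\rho\big((\alpha_j/\alpha)^q\big)\le\log d+q(d-1)W_k(\alpha).
\end{equation}

Now fix $y\in Y_p$, and embed $\oQ$ in $\oQ_p$ so as to induce $y$. We apply Lemma \ref{local} with
$F=k_y$, $L=l_y=F(\alpha)$, and $x=\alpha$. The elements of $\Sigma$ carry $\alpha$ to distinct members of
$\{\alpha_2,\dots,\alpha_d\}$, and $\rho_y$ is nonnegative. It follows that
\[
\sum_{j=2}^d\rho_y\big((\alpha_j/\alpha)^q\big)\ge q\big(\Delta_{l/k}(y)-\log q\big)^+.
\]
We integrate this over $Y_p$. The other finite places contribute nonnegative terms to the left of
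(\ref{upper}), and (\ref{wildeq}) follows on dividing by $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $q$ be the least power of $p$ with $q\ge\log d$. As $\log d>1$, we have $p\le q<p\log d$. We use
(\ref{wildeq}) with $k=\Q$, together with (\ref{disc}) and the bound $W_{\Q}(\alpha)\le2h(\alpha)$. This
gives
\[
\frac{\nu}{d}\log p\le\log(p\log d)+1+2\log M(\alpha).\qedhere
\]
\end{proof}

For extensions of small degree the whole different can be estimated at once. The next lemma is a variant
of \cite[Theorem D]{JT}, with $W_k$ in place of $h$. We need it only to allow $R>1$ in
Theorem \ref{thm2}.

\begin{lemma}\label{small}
Let $k$ be a number field, let $\alpha\in\oq$ be stable over $k$, and let $l=k(\alpha)$ have degree $r$
over $k$. Then for each integer $T\ge2$ we have
\[
\int_{Y_0}\Delta_{l/k}\dla\le\frac{r\log T}{T-1}+2r^2T\,W_k(\alpha).
\]
\end{lemma}

\begin{proof}
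Let $\alpha=\alpha_1,\dots,\alpha_r$ be the conjugates of $\alpha$ over $k$, and write $W=W_k(\alpha)$.
Put $\gamma_j=\alpha_j^r/(\alpha_1\cdots\alpha_r)$ and $\gamma=\gamma_1$. Then $h(\gamma)\le rW$. For
$j\ge2$, the quotient $\gamma_j/\gamma=(\alpha_j/\alpha)^r$ has height at most $rW$ and is not a root of
unity. In particular $l=k(\gamma)$.

At a finite place $y$, one of $\gamma$ and $\gamma^{-1}$ is integral, and we take it for $x$ in
(\ref{gen}). If $\gamma_j$ is conjugate to $\gamma$ over $k_y$, then $\|\gamma_j\|_y=\|\gamma\|_y$. So the
corresponding factor of $f'(x)$ has absolute value $\|x\|_y\|1-\gamma_j/\gamma\|_y$. Hence
\[
\Delta_{l/k}(y)\le(r-1)\big|\log\|\gamma\|_y\big|+\sum_{j=2}^r\rho_y(\gamma_j/\gamma).
\]
The integral of $\big|\log\|\gamma\|_y\big|$ over $Y$ is $2h(\gamma)$. By Corollary \ref{mig},
\[
\int_{Y_0}\Delta_{l/k}\dla\le(r-1)\Big(2rW+\frac{\log T}{T-1}+\frac{T+1}{3}\,rW\Big),
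\]
and it remains to note that $2+(T+1)/3\le2T$.
\end{proof}

\section{A lower bound for the Mahler measure}

\begin{theorem}\label{large}
Let $S$ be a set of $s\ge1$ primes with product $P$. If $\alpha\in\Q_S^{\times}$ is stable over $\Q$ and
has degree $d\ge P^{20}$, then
\[
\log M(\alpha)>\frac{1}{30s}.
\]
\end{theorem}

\begin{proof}
As $\alpha$ is stable and $d\ge2$, it is not a root of unity. For $p\in S$, let $q_p$ be the least power
of $p$ with $q_p\ge15s\log d$. Then $p\le q_p<15ps\log d$, so that
\[
n=\prod_{p\in S}q_p\le P(15s\log d)^s.
\]
The field $l=\Q(\alpha)$ is unramified outside $S$, and $\|n\|_y=q_p^{-1}$ for $p\in S$ and $y\in Y_p$.
Summing (\ref{wildeq}) over $p\in S$ gives
\[
E_{l/\Q}(n)\le\tfrac1{15}+2s\log M(\alpha).
\]
Theorem \ref{spec} now implies that
\begin{equation}\label{master}
\Big(\frac nd+s\Big)\log M(\alpha)>\frac1{15}.
\end{equation}

It remains to check that $n\le d$. We have $\log d\le(2s/e)\,d^{1/(2s)}$. We also have $P\ge2^s$ and
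$P\ge s!\ge(s/e)^s$. Since $30e<2^7$, it follows that
\[
n\le P\,(30e)^s\,(s/e)^{2s}\sqrt d\le P^{10}\sqrt d\le d.
\]
So the first factor in (\ref{master}) is at most $2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $S$ be the set of primes that ramify in $\Q(\alpha)$, and let $s=|S|$. If $S$ is empty, then $\alpha$
is rational by Minkowski's theorem, and $M(\alpha)\ge2$. Otherwise Lemma \ref{stable} supplies
$\beta\in\Q(\alpha)\subseteq\Q_S$, stable over $\Q$ of some degree $d_0$, with $M(\beta)=M(\alpha)$. Put
\[
\phi(t)=\frac{\log\log3t}{\log3t}.
\]
This function is continuous and positive for $t\ge1$, and decreasing for $t\ge6$. If $d_0\ge P^{20}$, then
Theorem \ref{large} gives
\[
\log M(\beta)>\frac1{30s}\ge\frac{\log2}{30\log P}\gg\phi(P)^3.
\]
If $d_0<P^{20}$, then (\ref{dob}) gives
\[
\log M(\beta)\gg\phi(P^{20})^3\ge20^{-3}\phi(P)^3.
\]
The implied constants are absolute.
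\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Lemma \ref{stable} and Theorem \ref{large}, each of the values in question is attained at a number of
degree less than $\prod_{p\in S}p^{20}$. By Northcott's theorem there are only finitely many such values.
\end{proof}

\section{Statement and proof of the general theorem}

The following result contains Theorem \ref{thm2}. We get (\ref{rel1}) when $\Gamma$ is the group of roots
of unity, and (\ref{rel2}) when $\Gamma=K^{\di}$. It also gives the bound predicted by R\'emond for a
finitely generated group, in a form involving the distance to its division group, for numbers of
restricted ramification.

\begin{theorem}\label{general}
Let $K\subseteq\oQ$ have bounded root discriminant, let $S$ be a finite set of primes, and let $R\ge1$.
Let $\Gamma$ be either $K^{\di}$, or $\langle g_1,\dots,g_t\rangle^{\di}$ with $t\ge0$ and
$g_1,\dots,g_t\in K^{\times}$. Then there is a constant $c=c(K,S,R,\Gamma)>0$ such that
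\[
[K(\alpha):K]\,h_{\Gamma}(\alpha)\ge c
\]
for every $\alpha\in\oq\setminus\Gamma$ with $[K_S(\alpha):K_S]\le R$.
\end{theorem}

\begin{proof}
We may enlarge $S$, so we assume that $s=|S|\ge1$. Let $P$ be the product of the primes in $S$. We first
make two choices that do not depend on $\alpha$. Fix an integer $T\ge2$ with
\[
\frac{R\log T}{T-1}\le\frac1{50}.
\]
Fix a number field $k_0\subseteq K$ such that $\log\rd(k)\le\log\rd(k_0)+\frac1{50}$ for all number fields
$k\subseteq K$, and put $n_0=|\disc k_0|$. The different of $k_0/\Q$ divides $n_0$, so
$E_{k_0/\Q}(n_0)=0$. For each number field $k$ with $k_0\subseteq k\subseteq K$, we deduce from (\ref{E1})
and (\ref{disc}) that
\begin{equation}\label{base}
E_{k/\Q}(n_0)\le E_{k/k_0}(1)=\log\rd(k)-\log\rd(k_0)\le\tfrac1{50}.
\end{equation}

The number $\beta$ in Lemma \ref{stable} lies in $K(\alpha)\setminus\Gamma$, and so it satisfies the
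hypotheses imposed on $\alpha$. In view of (\ref{scale}), we may assume that $\alpha$ itself is stable
over $K$. Let $d=[K(\alpha):K]$.

\smallskip
\emph{The case $d\ge2$.} Put $W=W_K(\alpha)$, which is positive because $\alpha$ is stable. Choose a
number field $k$ with $k_0\subseteq k\subseteq K$, so large that the minimal polynomials of $\alpha$ over
$K$ and over $K_S$ have their coefficients in $k$ and in $k_S$, respectively. Then $\alpha$ has the same
conjugates over $k$ as over $K$. So it is stable over $k$, and $W_k(\alpha)=W$.

Let $l=k(\alpha)$ and $k'=l\cap k_S$. As $k_S/k$ is Galois, we have
\[
[l:k']=[k_S(\alpha):k_S]\le R.
\]
At the finite places not over $S$ the extension $k'/k$ is unramified, and so
$\Delta_{l/k}=\Delta_{l/k'}$ there. Lemma \ref{small}, applied over $k'$, shows that
\begin{equation}\label{outside}
\sum_{p\notin S}\int_{Y_p}\Delta_{l/k}\dla\le\tfrac1{50}+2R^2TW.
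\end{equation}
For $p\in S$ let $q_p$ be the least power of $p$ with $q_p\ge50s\log d$, and put
\begin{equation}\label{n}
n=\prod_{p\in S}q_p\le P(50s\log d)^s.
\end{equation}
Adding (\ref{outside}) to the inequalities (\ref{wildeq}) for $p\in S$, we get
\begin{equation}\label{Erel}
E_{l/k}(n)\le\tfrac2{50}+(sd+2R^2T)W.
\end{equation}

Now select $\sigma\in\Aut(\oQ/K)$ with $h(\sigma\alpha/\alpha)=W$, and let $l'=\sigma l$. From
(\ref{E1}), (\ref{E2}), (\ref{base}), and (\ref{Erel}), we find that
\[
E_{ll'/\Q}(n_0n^2)\le E_{k/\Q}(n_0)+2E_{l/k}(n)\le\tfrac1{10}+2(sd+2R^2T)W.
\]
The number $\sigma\alpha/\alpha$ lies in $ll'$ and is not a root of unity. We apply Theorem \ref{spec} to
it with the integer $n_0n^2$, and conclude that
\[
W>\frac{1}{20\,(sd+n_0n^2+2R^2T)}.
\]
By (\ref{n}), the quotient $n^2/d$ is bounded in terms of $S$. Hence $dW$ is bounded below by a positive
constant depending only on $K$, $S$, and $R$. Since $\Gamma\subseteq K^{\di}$, inequality (\ref{gv}) gives
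$h_{\Gamma}(\alpha)\ge V_K(\alpha)\ge\frac12W$. This settles the first case.

\smallskip
\emph{The case $d=1$.} Here $\alpha\in K^{\times}\setminus\Gamma$, so
$\Gamma=\langle g_1,\dots,g_t\rangle^{\di}$. As in \cite{JT}, Theorem \ref{spec} and (\ref{base}) show
that every $\eta\in K^{\times}$ other than a root of unity satisfies
\begin{equation}\label{bog}
h(\eta)>\frac1{12n_0}.
\end{equation}
We pass from $h$ to $h_{\Gamma}$ by an argument of R\'emond (see \cite[Section 2]{grizzard}). Fix an
integer $Q>24n_0\sum_ih(g_i)$. Modulo roots of unity, any $\gamma\in\Gamma$ has the form
$\prod_ig_i^{a_i}$ with $a_i\in\Q$. By Dirichlet's theorem there are integers $1\le m\le Q^t$ and
$b_1,\dots,b_t$ such that $|ma_i-b_i|\le Q^{-1}$ for each $i$. The number
$\eta=\alpha^m\prod_ig_i^{-b_i}$ belongs to $K^{\times}$, and it is not a root of unity because
$\alpha\notin\Gamma$. So (\ref{bog}) yields
\[
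\frac1{12n_0}<h(\eta)\le m\,h(\alpha/\gamma)+Q^{-1}\sum_{i=1}^th(g_i)
\le Q^t\,h(\alpha/\gamma)+\frac1{24n_0}.
\]
Therefore $h_{\Gamma}(\alpha)\ge(24n_0Q^t)^{-1}$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV}
D.~Allcock and J.~D.~Vaaler, A Banach space determined by the Weil height,
\emph{Acta Arith.} 136 (2009), 279--298.

\bibitem{AD}
F.~Amoroso and S.~David, Le probl\`eme de Lehmer en dimension sup\'erieure,
\emph{J. Reine Angew. Math.} 513 (1999), 145--179.

\bibitem{ADv}
F.~Amoroso and R.~Dvornicich, A lower bound for the height in abelian extensions,
\emph{J. Number Theory} 80 (2000), 260--272.

\bibitem{BZ}
E.~Bombieri and U.~Zannier, A note on heights in certain infinite extensions of $\Q$,
\emph{Rend. Lincei Mat. Appl.} 12 (2001), 5--14.

\bibitem{chen}
Chen, with OpenAI Codex, Lehmer bounds in composita of normal closures and the Bogomolov property,
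preprint, 15 December 2026 (cited here as reported in \cite{JT}).

\bibitem{CDPT}
A.~Conti, I.~Del Corso, A.~Plessis, and L.~Terracini, Small points in radical extensions of number fields,
arXiv:2607.29208.

\bibitem{dob}
E.~Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial,
\emph{Acta Arith.} 34 (1979), 391--401.

\bibitem{grizzard}
R.~Grizzard, Remarks on R\'emond's generalized Lehmer problems, arXiv:1710.11614.

\bibitem{GV}
R.~Grizzard and J.~D.~Vaaler, Multiplicative approximation by the Weil height,
\emph{Trans. Amer. Math. Soc.} 373 (2020), 3235--3259; arXiv:1710.08399.

\bibitem{JT}
P.~K.~Jha and R.~Thangadurai, Heights in algebraic extensions of bounded root discriminant,
arXiv:2612.33963.

\bibitem{lehmer}
D.~H.~Lehmer, Factorization of certain cyclotomic functions,
\emph{Ann. of Math.} 34 (1933), 461--479.

\bibitem{matveev}
E.~M.~Matveev, A relationship between the Mahler measure and the discriminant of algebraic numbers,
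\emph{Math. Notes} 59 (1996), 293--297.

\bibitem{mignotte}
M.~Mignotte, Approximation des nombres alg\'ebriques par des nombres alg\'ebriques de grand degr\'e,
\emph{Ann. Fac. Sci. Toulouse Math.} (5) 1 (1979), 165--170.

\bibitem{OAI}
OpenAI, Absolute spectral height inequalities on the projective line,
preprint, 14 December 2026 (used here in the form derived in \cite{JT}).

\bibitem{rausch}
U.~Rausch, On a theorem of Dobrowolski about the product of conjugate numbers,
\emph{Colloq. Math.} 50 (1985), 137--142.

\bibitem{remak}
R.~Remak, \"Uber Gr\"ossenbeziehungen zwischen Diskriminante und Regulator eines algebraischen
Zahlk\"orpers, \emph{Compositio Math.} 10 (1952), 245--285.

\bibitem{remond}
G.~R\'emond, G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de
Zilber--Pink, in \emph{Around the Zilber--Pink conjecture}, Panor. Synth\`eses 52 (2017), 243--284.

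\bibitem{serre}
J.-P.~Serre, \emph{Local Fields}, Springer-Verlag, New York, 1979.

\bibitem{silverman}
J.~H.~Silverman, Lower bounds for height functions, \emph{Duke Math. J.} 51 (1984), 395--403.

\bibitem{smyth}
C.~J.~Smyth, On the product of the conjugates outside the unit circle of an algebraic integer,
\emph{Bull. London Math. Soc.} 3 (1971), 169--175.

\end{thebibliography}
\end{document}
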